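\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainA}{Theorem \ref{thm:main}}
\newtheorem*{mainB}{Theorem \ref{thm:light}}
\newtheorem*{mainC}{Theorem \ref{thm:udg}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\def\thmMain{There is an absolute constant $t$ such that every finite set of points in the plane has a plane $t$-spanner of maximum degree at most three.}
\def\thmLight{For every integer $r\ge1$, every set of $n$ points in the plane has a plane $O(r)$-spanner with maximum degree at most three, lightness $O(1)$, and at most $(1+1/r)n$ edges.}
\def\thmUDG{There is an absolute constant $t'$ with the following property. For every connected unit disk graph $G$ there is a plane graph $H$ on the same points, of maximum degree at most three and lightness $O(1)$, whose edges have length at most $t'$ and which satisfies $\dist_H\le t'\cdot\dist_G$.}

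\title{Lightweight Plane Spanners of Maximum Degree Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Answering Open Problem 4 in the book of Narasimhan and Smid \cite{ns}, we prove that every finite set of points in the Euclidean plane has a plane spanner of maximum degree three whose stretch factor is bounded by an absolute constant. The edges are straight, no Steiner points are added, and no general position assumption is made. Degree three is the least possible, and the best earlier bound was four. The spanner can also be made lightweight, with barely more edges than a tree. For unit disk graphs it gives a light, crossing-free topology of degree three, at the unavoidable price of a constant factor in the communication range. Our stretch constant is very large, and we make no attempt to optimize it.
\end{abstract}

\section{Introduction}

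Let $P$ be a finite set of points in the plane, and let $H$ be a graph on $P$ whose edges are line segments, weighted by their lengths. We call $H$ a \emph{$t$-spanner} if
\[\dist_H(p,q)\le t\,|pq|\]
for all $p,q\in P$, and we call $t$ its \emph{stretch factor}. The graph is \emph{plane} if its edges meet only at common endpoints. Its \emph{lightness} is the ratio of its weight to that of a minimum spanning tree of $P$.

Topology control in wireless networks asks for several of these properties together. Small stretch keeps routes short, small degree and weight keep the network cheap, and planarity supports geometric routing. Kanj, Perkovi\'c, and Xia \cite{kpx} gave a local construction of light plane spanners of bounded degree for unit disk graphs. Eppstein and Khodabandeh \cite{ek} gave a distributed construction with stretch arbitrarily close to one, bounded degree, constant lightness, and a constant average number of crossings per node. At such small stretch crossings are necessary, and Luu and T\'oth \cite{lt} recently bounded how many. This leads to the question at the other end of the trade-off: if there are no crossings at all, and any constant stretch is acceptable, how small can the degree be?

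The answer is at least three, because graphs of degree two on square grids have unbounded stretch \cite{ns}. When crossings are allowed, Salowe \cite{salowe} achieved degree four and Das and Heffernan \cite{dh} achieved degree three. Plane spanners were introduced by Chew \cite{chew}, and Bose, Gudmundsson, and Smid \cite{bgs} were the first to bound their degree, by $27$. A series of improvements brought this down to $14$ \cite{kp}, then to six \cite{bghp}, and finally to four, in the work of Bonichon, Kanj, Perkovi\'c, and Xia \cite{bkpx}. Kanj, Perkovi\'c, and T\"urko\u{g}lu \cite{kpt} later obtained degree four with stretch $20$.

Degree three has been reached for points in convex position \cite{kpt,biniaz}, for rectangular grids, and with the help of Steiner points \cite{biniaz}. For arbitrary point sets the choice between three and four has remained open. The question is Open Problem 4 in \cite{ns}; see also the survey of Bose and Smid \cite{bs}. In this paper we show that the answer is three.

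\subsection{Contributions}

Our main result is the following.

\begin{mainA}\thmMain\end{mainA}

A known pruning theorem for planar graphs then gives lightness, and with it a statement for unit disk graphs.

\begin{mainB}\thmLight\end{mainB}

\begin{mainC}\thmUDG\end{mainC}

As in \cite{salowe,dh}, we build a spanner on a sparse subset of \emph{hubs} and share out the edges of each hub among nearby points. Our hubs form a density net in the sense of Chan, Dinitz, and Gupta \cite{cdg}. Planarity makes this plan difficult in two ways.

First, an edge can be moved to a new endpoint only if there is room on both sides of it. Demanding room proportional to its length fails on nearly flat fractal curves, as Eppstein's work on $\beta$-skeletons shows \cite{beta}. In Section~\ref{sec:skeleton} we find a \emph{skeleton} whose edges have just enough room. The stopping rule used there is in the spirit of Jones's traveling salesman theorem \cite{jones}, and the removal of nearly identical edges follows the gap property \cite{cdns}.

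Second, all the other points must be attached without crossing these edges, and they have no nearby points with which to share their degree. In Sections~\ref{sec:partition} and~\ref{sec:adjust} we divide the plane into convex cells with one hub at a corner of each, and we give the cells around a hub distinct points at which to connect to it. In Section~\ref{sec:graph} we run one path through each cell. This leaves a spare edge at almost every point, and we use these spare edges to follow the skeleton and to join paths that come close together. Convex partitions have been used before to construct trees of degree three \cite{hst}, and Biniaz et al.~\cite{biniaz} join two convex chains by a matching.

\section{Preliminaries}

\subsection{Spanners and constants}

We use Ramsey's theorem and two results on spanners. Keil and Gutwin \cite{kg} proved that the Delaunay triangulation is a $2.42$-spanner. For a degenerate set we use a triangulation obtained by a small perturbation, to which the bound extends by continuity. Alth\"ofer et al.~\cite{addjs} proved that, for each integer $r\ge1$, a connected weighted planar graph on $n$ vertices has a subgraph that preserves distances within a factor $2r+1$, has at most $(1+1/r)n$ edges, and weighs at most $1+1/r$ times the graph's minimum spanning tree.

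Let $\delta=1/100$. We use absolute constants
\[1\gg\kappa\gg\theta\gg\eta\gg\gamma\gg\xi\gg\alpha\gg\beta\gg\sigma\gg1/k\gg1/M\gg\zeta\gg\omega\gg\tau,\]
each chosen small enough in terms of those before it. They enter the construction in this order, except that $k$ and $M$ are needed to define the hubs. Asymptotic notation and the letter $c$ may hide dependence on the constants that have entered so far, but never on $P$. In Sections~\ref{sec:skeleton}--\ref{sec:adjust} they hide no dependence on $k$ or $M$. When a constant is displayed, as in $O(\omega)$, the hidden factor depends only on earlier constants.

The \emph{rhombus of angle $\varphi$} on a segment has that segment as a diagonal, and its sides make angle $\varphi$ with it. Each half is a \emph{triangle of angle $\varphi$}.

\subsection{Hubs}

If $|P|<k$, some direction makes an angle $\Omega(1/k^2)$ with the normal of every segment between points of $P$. The path that visits $P$ in order along this direction is a plane $O(k^2)$-spanner. So assume $|P|\ge k$.

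Let $\rho_p$ be the radius of the smallest closed disk centered at $p$ that contains at least $k$ points of $P$. Scan the points by increasing $\rho_p$, and make $p$ a \emph{hub} if there is no hub within distance $M\rho_p$. Add three \emph{dummy} hubs, with $\rho=0$, at the corners of a huge equilateral triangle centered at a point of $P$. Distinct hubs satisfy
\begin{equation}\label{eq:sep}
|ss'|>M\max(\rho_s,\rho_{s'}).
\end{equation}
Write $d(x)$ for the distance from $x$ to the nearest hub. The \emph{zone} of a hub $s$ is the disk $B(s,M^{1/3}\rho_s)$.

\begin{lemma}\label{lem:sparse}
The number of points of $P$ in a zone, or in a disk $B(x,d(x)/2)$, is bounded in terms of $k$ and $M$.
\end{lemma}
\begin{proof}
Every $p\in P$ has a hub $s$ with $|ps|\le M\rho_p$ and $\rho_s\le\rho_p$. Hence $\rho_p\ge d(p)/M$. If $p$ is in the zone of $s'$, then also $\rho_p\ge\rho_{s'}/2$, using \eqref{eq:sep} when $s\ne s'$. The open disk $B(p,\rho_p)$ contains fewer than $k$ points, so the claim follows by packing.
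\end{proof}

\subsection{Tame paths}

A polygonal path is \emph{tame} if the part between any two of its points, vertices or not, is at most a constant times longer than their distance. In particular, a tame path is simple.

\begin{lemma}\label{lem:path}
Let $X$ be a finite set of diameter at most $R$, and let $y\in X$. Suppose that for every $r$ there are $O(1)$ points of $X$ at distance between $r$ and $2r$ from $y$. Let $h,g$ be $1$-Lipschitz affine functions with $h(y)=0$ and $g(y)=\Theta(R)$, such that $h(p)=\Omega(|py|)$ and $g(p)\ge0$ for all $p\in X$. Then $X$ has a spanning path starting at $y$ with the following properties.
\begin{enumerate}
\item[(a)] It is tame, and it stays tame if a vertex is bypassed.
\item[(b)] Through each vertex $p$ there is a line, within angle $\omega$ of the level line of $h/(h+g)$ at $p$, that separates the part of the path before $p$ from the part after $p$. Each point $q$ of the path is at distance $\Omega(|pq|)$ from this line.
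\end{enumerate}
\end{lemma}
\begin{proof}
On the convex hull of $X$ we have $h+g=\Theta(R)$. So the projective map $x\mapsto y+R(x-y)/(h(x)+g(x))$ is bi-Lipschitz there. It preserves segments and turns the level lines of $h/(h+g)$ into those of $h$. We may therefore assume that $g$ is constant.

For each integer $j$ choose $t_j\in[2^j,2^{j+1})$ so that no value $h(p)$ lies within $ct_j$ of $t_j$. These thresholds divide $X\setminus\{y\}$ into groups of $O(1)$ points. For group $j$, choose a slight rotation $h_j$ of $h$ about $y$ with $|h_j(p)-h_j(q)|=\Omega(|pq|)$ for all $p,q$ in the group. Visit the groups in order, sorting group $j$ by $h_j$.

Points $p,q$ in different groups satisfy $|h(p)-h(q)|=\Omega(|py|+|qy|)$. If the rotations are small enough, every $h_j$ satisfies the same bound with the same sign. This proves (b). It also proves tameness for a subpath containing internal edges of at most one group, because some $h_j$ increases along it at rate $\Omega(1)$. Any other subpath crosses the whole gap around a threshold. The distance between its ends is then $\Omega(h(q))$, where $q$ is its later end, and its length is $O(h(q))$ by a geometric sum. These arguments also apply to a subsequence of the vertices.
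\end{proof}

\section{Skeleton Construction}\label{sec:skeleton}

In this section we construct a plane graph on the hubs. It approximates their distances up to short jumps, and its edges stay away from each other and from the hubs.

\subsection{The algorithm}

Fix the Delaunay triangulation of the hubs. For an edge $e$, consider the smallest disk that has the ends of $e$ on its boundary and no hub inside. The side of $e$ containing its center is the \emph{front} of $e$, with ties broken arbitrarily, and the other side is the \emph{back}. Call $e$ \emph{stout} if the radius is at most $|e|/\theta$, and \emph{flat} otherwise. There is no hub inside the rhombus of angle $\theta/4$ on a stout edge.

The disk of a flat edge $e$ circumscribes the triangle at its back. The other two sides of that triangle are the \emph{children} of $e$, and each makes an angle less than $\theta$ with $e$. A flat child has this triangle at its front, so a flat edge is the child of at most one edge.

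Draw a flat edge $e$ horizontally with its front up. Replace it by its children, and continue to replace every flat edge that makes an angle less than $\theta$ with $e$. The resulting path is the \emph{frontier} of $e$. It is monotone, it lies below $e$, and its edges make angles less than $2\theta$ with $e$. The polygon between $e$ and its frontier is the \emph{pocket} of $e$. Flat edges that are not children have \emph{generation} $0$. The flat edges on the frontier of an edge of generation $i$ have generation $i+1$. The pockets of all these edges have disjoint interiors.

Each edge $e$ of positive generation is now split into \emph{pieces}. For a vertex $u$ of its frontier, let $\ell_u$ be $\eta$ times the total length of the frontier edges at $u$. Let $u^+$ and $u^-$ be the points at distance $\ell_u$ directly above and below $u$. To process a pair $u,v$ of frontier vertices, take the upper convex hull of $u^-$, $v^-$, and the points $w^+$ for all $w$ strictly between $u$ and $v$. If this hull is the segment $u^-v^-$, output the piece $uv$. Otherwise process the pairs corresponding to consecutive hull vertices. We start with the two ends of $e$. The front of a piece is its upper side, and its \emph{floor} is the part of the frontier below it.

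Two edges are \emph{close} if their ends can be matched at distances at most $\eta$ times the length of the shorter one. The \emph{skeleton} consists of
\begin{itemize}
\item a maximal set of stout edges, no two of them close, that includes the three outer edges, and
\item every piece whose floor has at least two edges and which makes an angle at most $\theta/4$ with the edge it came from.
\end{itemize}
Each of these pieces lies in its pocket, strictly above its floor except at its ends. Hence the skeleton is plane.

\subsection{The analysis}

A \emph{jump} is a straight move between two hubs that need not be adjacent.

\begin{lemma}\label{lem:route}
Any two hubs $s,s'$ are joined by a walk made of skeleton edges of total length at most $3|ss'|$ and jumps of total length at most $\delta|ss'|$. In particular, the skeleton is connected.
\end{lemma}
\begin{proof}
First we bound the total vertical variation of the pieces of an edge $e$. Suppose that in the call on $u,v$ all the points $w^+$ lie on or below a segment $u^*v^*$, where $u^*\in u^-u^+$ and $v^*\in v^-v^+$. We claim that the output, drawn through the lowered points, has variation at most that of the path $u^-u^*v^*v^-$ plus $4\sum_w\ell_w$, summed over the vertices between $u$ and $v$.

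The hull is concave and lies below this path, so its variation is no larger. Each hull edge serves as $u^*v^*$ for a recursive call, and a new hull vertex $w$ adds two vertical segments of length $2\ell_w$. The claim follows by induction. The hull in the first call has variation $O(\max\ell_w)$, and $\sum\ell_w\le3\eta|e|$. So the pieces have variation $O(\eta)|e|$, and those steeper than $\theta/4$ have total length $O(\eta/\theta)|e|$.

Now take a Delaunay path of length at most $2.42|ss'|$. A flat edge that does not have positive generation was replaced in forming some frontier, so we may substitute a part of that frontier for it. Next substitute pieces for the edges of positive generation, and turn the pieces steeper than $\theta/4$ into jumps. Every remaining segment is a skeleton edge or a stout edge, and a stout edge can be replaced by a close skeleton edge and two jumps. The length grows by a factor $1+O(\theta)$, and the jumps have total length $O(\eta/\theta)|ss'|$. Connectivity follows by induction on $|ss'|$.
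\end{proof}

\begin{lemma}\label{lem:room}
Let $e=ab$ be a skeleton edge and let $x=\lambda a+(1-\lambda)b$ be a point of $e$.
\begin{enumerate}
\item[(a)] There is no hub inside the half-disk on the front of $e$, and no other skeleton edge enters the triangle of angle $c$ on its front.
\item[(b)] If $e$ is a piece and $f$ is the floor edge below $x$, then the floor lies at depth at least $\frac\eta4\min(|f|,|xa|,|xb|)$ below $x$.
\item[(c)] Every other skeleton edge is at distance $\Omega(d(x))$ from $x$.
\item[(d)] Every hub $s\ne a,b$ satisfies $|xs|\ge\sqrt M\,\bigl(\rho_s+\lambda\rho_a+(1-\lambda)\rho_b\bigr)$.
\end{enumerate}
\end{lemma}
\begin{proof}
First let $e$ be a piece of $e_1$, where $e_1$ is on the frontier of $e_2$. A ray normal to $e$ on its front runs through the pocket of $e_1$, crosses $e_1$, and then stays in the empty disk of $e_1$ for a length of at least $|e_1|$. So the half-disk is empty. The triangle of angle $\theta/8$ on the front of $e$ lies in the union of the pocket of $e_1$ and the triangle of angle $\theta/2$ on the front of $e_1$. Since $e_1$ makes an angle at least $\theta$ with $e_2$, the latter triangle lies in the pocket of $e_2$ and avoids the skeleton pieces there. This proves (a).

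By the stopping rule, an inner floor vertex $w$ has depth at least $\ell_w$ plus the linear interpolation of $\ell_a$ and $\ell_b$. This gives (b). Consequently $d(x)$ is at most a constant times the depth at $x$. A disk of radius $c\,d(x)$ about $x$ therefore lies between the floor and the front triangle's upper sides, which proves (c) when either edge is a piece.

Suppose two stout skeleton edges pass within $c\,d(x)$ of each other at $x$. Both extend at least $d(x)/2$ in each direction and they do not cross, so their angle is $O(c)$. In each direction, the nearer of their two ends lies outside the empty rhombus of the other edge. So corresponding ends are within $O(c/\theta)$ times the shorter length. For small $c$ the edges are close, a contradiction. This completes (c). For a stout edge, the half-disk lies in its empty disk. An edge entering a thin triangle on its front must then pass near its midpoint, and (c) gives (a).

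For (d), let $n_s$ be the distance from $s$ to the nearest other hub. By \eqref{eq:sep} it is enough to show that $n_s+\lambda n_a+(1-\lambda)n_b=O(|xs|)$. Assume $|xa|\le|xb|$. If $|xa|=O(|xs|)$, this holds because $n_s,n_a\le|sa|$ and $(1-\lambda)n_b\le|xa|$. That covers stout edges, and pieces for which $f$ ends at $a$ or $b$. In the remaining case $|xs|$ is at least a constant times the depth at $x$. This depth is at least $\eta(|f|+\lambda n_a+(1-\lambda)n_b)$, and $n_s$ is at most the distance from $s$ to one of the ends of $f$.
\end{proof}

\section{Convex Partition}\label{sec:partition}

Next we divide the faces of the skeleton into convex cells, each with one hub at a corner. Every point of a cell will be about as near to this hub as to any other. Voronoi cells have that property too, but they can be arbitrarily thin, and ours must not be. Throughout this section let
\[\varphi=\kappa^{10},\qquad\psi=\kappa^{15},\qquad\eps=\kappa^{100}.\]

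\subsection{The algorithm}

Cut out a bounded face of the skeleton. Along each boundary edge that has the face at its back, glue an isosceles triangle with apex angle $\eps$ onto the front. We regard these \emph{tall triangles} as separate sheets, and we will later discard most of each one. The result is a \emph{domain}: a simple polygon that may overlap itself in the plane. Visibility and paths are always taken within the polygon under discussion.

We repeatedly cut a domain into finished \emph{cells} and unfinished \emph{regions}. A corner of a region that is not a hub is an \emph{apex}. Let $r(x)$ be the distance from $x$ to the nearest visible hub in its region, and let $D(x)$ be the same distance in the whole domain. An open disk is \emph{free at $x$} if it contains $x$ but no hub visible from $x$. We maintain three invariants.
\begin{enumerate}
\item[(R1)] Each apex has angle in $[\eps,\pi-\eps]$, and both of its neighboring corners are hubs.
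\item[(R2)] If $y$ lies on a side joining an apex to a hub $a$, then some disk free at $y$ has $a$ on its boundary and has a center $z$ with $|yz|\le\varphi|za|$.
\item[(R3)] A side joining two hubs $a,b$ is a chord of a disk that is free at its midpoint and is centered within $\kappa^{14}|ab|$ of that midpoint.
\end{enumerate}

By (R1), only hubs are reflex corners. Hence $r$ and $D$ are shortest-path distances to the set of hubs. Also, the part of a free disk visible from $x$ is convex, and the disk is free at every point of that part. By shrinking the disk toward $a$, it suffices to check (R2) at the apex. The same shrinking shows that (R3) implies the conclusion of (R2) on the half of the side nearer to $a$. That conclusion gives
\begin{equation}\label{eq:grad}
r(y)\ge(1-2\varphi)|ya|.
\end{equation}

Initially, (R3) follows from Lemma~\ref{lem:room}(a). For a tall triangle, (R2) holds with the disk tangent to its base at $a$ and centered at the height of its apex. There are four kinds of steps. The segments they draw are called \emph{cuts}, and each cut is an \emph{arm}, a \emph{spoke}, or a \emph{chord}.

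\paragraph{Cone step.}
Let $o$ be an apex with neighbors $a,b$ and angle at most $\pi-\psi$, and let $s$ be its nearest visible hub. Draw two arms from $s$, at angle $\eps$ on either side of $so$, until they meet $oa$ and $ob$. If $s$ is $a$ or $b$, omit the arm on that side. The part between the arms is a cell.

If an arm meets $oa$ at $o'$, then $|oo'|=|os|\sin\eps/\sin(\eps+\angle aos)<|os|$. So the arm lies in the visible part of the free disk $B(o,|os|)$. The new apex $o'$ has angle $\eps+\angle aos$, which gives (R1). If $o'$ projects onto the segment $so$, then (R2) holds with the disk through $s$ centered at that projection. Otherwise it holds with center $o$, because $|oo'|\le2\eps|os|/\psi$.

\paragraph{Bridge step.}
This step is called by the next two. It is given hubs $s,s'$ on the boundary of the visible part $W$ of a free disk. With the scale $|ss'|=1$, the center of the disk is within $O(\kappa^{14})$ of their midpoint, and $W$ lies within $O(\kappa^{13})$ of $ss'$. The new cell is the intersection of $W$ with the rhombus of angle $\kappa^{11}$ on $ss'$.

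Each of the two long boundaries of $W$ crosses the whole disk and contains at most one apex. By \eqref{eq:grad}, a side that ends at an apex extends at most $O(\varphi)$ past the middle. So each long boundary is either part of one side joining two hubs, or parts of two sides meeting near the middle at an angle close to $\pi$.

The sides of the rhombus give up to four arms. An arm from $s$ meets a long boundary at a point $y$ with $|ys|=O(\kappa^2)$, creating an apex of angle about $\kappa^{11}$. Shrinking the disk toward $s$ gives (R2) for the arm. If $y$ is on a side joining hubs $a$ and $b$, with $a$ at the same end as $s$, then $y$ is in the half nearer to $a$; otherwise \eqref{eq:grad} for $b$ would contradict $r(y)\le|ys|$. Thus (R2) holds on $ya$, and $|as|=O(\kappa^2)$.

\paragraph{Wide step.}
Let $o$ be an apex with neighbors $a,b$ and angle greater than $\pi-\psi$. Scale so that $r(o)=1$. We consider only hubs visible from $o$. Call such a hub \emph{left} or \emph{right} if its direction from $o$ is within $\psi$ of $oa$ or of $ob$, respectively, and \emph{central} otherwise. Call a point $z$ \emph{admissible} if $|oz|$ is at most $\varphi$ times the distance from $z$ to its nearest hub. The admissible set is star-shaped about $o$ and lies between the disks of radii $\varphi-\varphi^2$ and $\varphi+2\varphi^2$.

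If some admissible point has a central nearest hub, draw a spoke from $o$ to that hub. This preserves the invariants and completes the step.

Otherwise let $u$ be the unit vector from $o$ toward $a$, and let $z^*=o+(\varphi-\varphi^2)u$. Let $z_a$ be the center given by (R2) at $o$; it is admissible and has $a$ as a nearest hub. If $z^*$ has a right nearest hub $s$, then $\langle z^*-z_a,s-a\rangle\ge0$. This gives $\langle z_a-o,u\rangle\ge\varphi-O(\varphi^2)$, so $z_a$ is within $O(\varphi^{3/2})=O(\psi)$ of the line $oa$. In either case, an admissible point within $O(\psi)$ of this line has a left nearest hub. The same holds with right in place of left.

Moving from one of these points to the other through $o$, we find a point with both a left nearest hub $s$ and a right nearest hub $s'$. It is the center of a free disk, and it is within $O(\psi)$ of the midpoint of $ss'$. If the visible part of this disk lies within $\kappa^{13}$ of $ss'$, apply the bridge step. Otherwise draw the chord $ss'$, which satisfies (R3) on both sides, and apply the bridge step on the side containing $o$.

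\paragraph{Start step.}
Suppose a region has no apex. Let $o$ maximize $r$, and scale so that $r(o)=1$. Let $A$ be the set of visible hubs on the boundaries of disks that are free at $o$ and centered within $\kappa^{12}$ of $o$. Then $o$ is in the convex hull of $A$. Indeed, an interior maximum is in the convex hull of its nearest hubs. If $o$ is on a side, then (R3) and maximality place it within $O(\kappa^{14})$ of the midpoint, so both ends of that side are in $A$.

Suppose first that no line through $o$ passes within $\kappa^{14}$ of all of $A$. The hull of $A$ then has width at least $\kappa^{14}$. Shrinking an inscribed disk toward $o$, we see that the hull contains a disk of radius $\kappa^{27}$ centered at a point $o^*$ within $2\kappa^{12}$ of $o$. The hull is on the inner side of every side of the region that passes near $o$, so $o^*$ is in the region and sees all of $A$. Draw spokes from $o^*$ to a maximal subset of $A$ whose directions differ pairwise by at least $\kappa^{28}$. Consecutive spokes make angles at most $\pi-\kappa^{28}$, so (R1) and (R2) hold.

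Otherwise $A$ lies within $\kappa^{14}$ of a line through $o$. By maximality, $o$ has nearest hubs $s,s'$ in both directions along this line. Let $o'$ be either point at distance $\kappa^{13}$ from $o$ perpendicular to the line. If $o'$ were visible from $o$, its nearest hub would belong to $A$, giving $r(o')^2\ge1-2\kappa^{27}+\kappa^{26}>1$. So neither point is visible. By convexity, the visible part of $B(o,1)$ lies within $O(\kappa^{13})$ of $ss'$, and we apply the bridge step.

\paragraph{Order of the steps.}
We take the tall triangles one at a time. For each, we process its apex and all the apexes created from it before moving on. The cells produced from the tall triangle on $e$ form the \emph{family} of $e$. We then finish the remaining regions, using start steps as needed.

Finally we refine the cells. Split each bridge cell by a \emph{middle cut} between its two long boundaries. On each boundary the cut ends at the apex, if there is one, and otherwise at the midpoint of the side. Every cell now has exactly one hub. Divide it by \emph{rays} from this hub into parts of angle at most $\gamma$, keeping the rays at angles $\Omega(\gamma)$ from each other and from the corners of the cell.

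\subsection{The analysis}

\begin{lemma}\label{lem:family}
The algorithm terminates. The family of $e$ covers the tall triangle on $e$, and it is separated from other cells only by chords.
\end{lemma}
\begin{proof}
Each new region has fewer hub corners than its parent, or as many hub corners and fewer apexes, except after a cone step with $s\in\{a,b\}$. Such a step increases the apex angle by $\eps$. This proves termination.

The long boundaries in a bridge step contain no apex of angle $\eps$. So each corner of a cell in the family is a hub, or lies on a side joining two hubs, or lies on a side incident to an apex of this family. By induction, no cell of the family enters another tall triangle. The regions left when the family is finished have none of its apexes, so they meet it only along sides that join two hubs.
\end{proof}

\begin{lemma}\label{lem:cover}
There is a constant $c_0>0$, depending only on $\kappa$, such that $D(x)\ge2c_0|xs|$ for every point $x$ of a cell with hub $s$.
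\end{lemma}
\begin{proof}
In this proof constants depend only on $\kappa$. Each cut has a rhombus of angle $c$ inside the region where it is drawn. This follows from convexity of the visible parts of the free disks used to draw it. For an arm or spoke, that part contains a triangle on each side spanned by the cut and a portion of the adjacent side or spoke, with angles $\Omega(1)$. For a chord, it contains the triangle $sos'$ on one side and a point at distance $\kappa^{13}$ on the other.

We claim that at a point $y$ of a cut, $D(y)$ is at least $c$ times the distance to the nearest hub end of the cut. The rhombus shows this except near an end that is not a hub. The far end of an arm of length $l$ is at distance $\Omega(l)$ from all corners of the region in which it is drawn. A sufficiently short path from that end can leave the region only across an earlier cut, at distance $\Omega(l)$ from the ends of that cut. There its rhombus gives $D=\Omega(l)$. The far end of a spoke is either the end of an arm of comparable length or the center of a start step, so the claim holds there too.

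Now let $x$ be in a cell, and measure $r$ in the region from which the cell was cut. The free disk defining the cell gives $r(x)\ge|xs|/2$. A shortest path from $x$ to a hub of the domain either stays in the region or first leaves it at a point $y$ of a cut. In the latter case $D(x)=|xy|+D(y)\ge|xy|+c\,r(y)\ge c\,r(x)$.
\end{proof}

\begin{lemma}\label{lem:fat}
In every cell, the angles are bounded away from $0$ and $\pi$, and each side not incident to the hub subtends an angle $\Omega(1)$ at the hub. In particular, the cell is \emph{fat}: it contains a disk whose radius is a constant fraction of its diameter.
\end{lemma}
\begin{proof}
For cone cells this follows from the angles computed above. For the halves of a bridge cell, it remains to check that the width at the middle is $\Omega(|ss'|)$. This follows from (R1) if a long boundary has an apex, from the rhombus if it is a chord, and from Lemma~\ref{lem:room}(a) if it is the front of a skeleton edge. The choice of rays preserves both properties. For fatness, consider the corner farthest from the hub and its two sides.
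\end{proof}

\section{Adjustments to the Partition}\label{sec:adjust}

We now fit the domains back together in the plane and separate the cells that meet at a hub. The segments bounding the cells are called \emph{walls}. We treat a side joining two hubs as two walls that meet at its midpoint. Thus every wall other than a middle cut starts at a hub.

We will move the walls several times. Each move displaces the line of a wall by at most $\lambda D(x)$ at every non-hub corner $x$ on it, where $\lambda$ is small in terms of the earlier constants. Walls that meet at a midpoint, or at the center of a start step, keep a common end. Other ends are extended or shortened, in order of creation, to the first earlier wall that they meet.

By Lemma~\ref{lem:fat}, each corner then moves by $O(\lambda)D(x)$, which is small compared with the sides at that corner. A wall that ended exactly at a corner may now end next to it, which only adds a short side to one cell. So the cells remain convex and fat, and Lemma~\ref{lem:cover} continues to hold outside the zones with $c_0$ in place of $2c_0$.

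\subsection{Roofs}

First rotate each arm, spoke, and ray in the family of $e$ by $O(\xi)$, so that it makes an angle at least $\xi$ with $e$.

Next bend each chord by moving its midpoint sideways, so that its halves turn through angle $\alpha$. The direction is chosen as follows. A skeleton edge that enters a sufficiently thin rhombus on the chord has no end in the wider rhombus from Lemma~\ref{lem:cover}, so it passes near the midpoint. By Lemma~\ref{lem:room}(c) there is at most one such edge. We bend away from it, or toward its back if it coincides with the chord.

Similarly, bend the side formed by the front of each skeleton edge $e$ forward through angle $\alpha$. This gives the \emph{outer roof} of $e$. Let $T_e$ be the triangle of angle $\beta$ on the front of $e$. Its two upper sides form the \emph{inner roof}. Discard the part of the tall triangle outside $T_e$. What remains of a cell is either empty or connected and locally convex, hence convex, and it retains its hub.

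Fill the space between the two roofs with two new triangular cells, the \emph{darts} of $e$, separated by a middle cut between the two peaks. The hubs of the darts are the ends of $e$. The cells now tile a part of the plane containing $P$.

\begin{lemma}\label{lem:roof}
\begin{enumerate}
\item[(a)] Every point $x$ of a cell with hub $s$ satisfies $|xs|=O(d(x))$.
\item[(b)] Every point $x\in T_e$ is at distance $\Omega(d(x))$ from all bent chords and from the roofs of all other edges.
\item[(c)] At an end of $e$, the cell across the inner roof from the dart belongs to the family of $e$. Its angle contains the direction of $e$ and extends at least $\alpha/2$ behind it.
\end{enumerate}
\end{lemma}
\begin{proof}
For darts, (a) follows from the empty half-disk in Lemma~\ref{lem:room}(a). For other cells, follow the segment from $x$ to its nearest hub. If it meets a roof, continue from the first such point $y$ along the roof to its nearer end, which takes length $O(d(y))$. This path stays in the domain of $x$, so $D(x)=O(d(x))$, and Lemma~\ref{lem:cover} applies.

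A path from $T_e$ to a wall in (b) crosses either a dart or $e$, so it suffices to consider $x\in e$. A point $y$ of such a wall, at distance $l$ from its hub, has $d(y)\le l$. It is at distance $\Omega(\alpha l)$ from $e$, by the direction of bending or by Lemma~\ref{lem:room}(a). This gives (b). The same angle bounds and the initial rotations give (c).
\end{proof}

\subsection{Ports}\label{sec:ports}

Every cell has angle $\Omega(1)$ at its hub, so the number of cells at a hub is bounded independently of $k$ and $M$. Let $s$ be a hub that is not a dummy. Color the pairs of points of $P$ in $B(s,\rho_s)$ by their direction, rounded to precision $\sigma^2$. For $k$ large enough, Ramsey's theorem provides one point for each cell at $s$, such that all the segments between these points are within angle $\sigma^2$ of one direction. We call the points \emph{ports}, and we draw this direction, the \emph{axis}, horizontally.

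Rotate the walls by $O(\sigma)$ so that each makes an angle at least $\sigma$ with the axis of its hub. Then choose a ``vertical'' direction at $s$, within one degree of the perpendicular to the axis, at angle at least $10\beta$ from every wall at $s$. By Lemma~\ref{lem:sparse}, we can also keep its angle with every segment between points of $P$ in the zone bounded below in terms of $k$ and $M$.

Two \emph{end cells} contain the two directions of the axis. The others are upper or lower cells. Give the leftmost and rightmost ports to the end cells. Assign the remaining ports so that the upper cells receive theirs in left-to-right order, and so do the lower cells.

The two sequences may be interleaved freely, with one exception. Call a skeleton edge \emph{axial at $s$} if it ends at $s$ and is within angle $10\beta$ of the axis. By Lemma~\ref{lem:room}(c) there is at most one in each direction. By Lemma~\ref{lem:roof}(c), its dart is an end cell or is adjacent to one. In the second case, give the dart the port next to that end port.

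Consider a wall that points up and to the right and separates cells with ports $y$ and $y'$, where $y$ is left of $y'$. Draw a segment from $y$, rising at one third of the wall's angle with the axis, until it reaches the vertical through $y'$ at a point $v$. Move the start of the wall from $s$ to $v$, and add the walls $yv$ and $vy'$. Treat the other three quadrants symmetrically.

Each cell now has its own port on its boundary, and its new corners are convex. The new walls enclose a polygon, the \emph{spine} of $s$, which the verticals through the ports divide into convex \emph{slabs}. We refer to cells and spines together as \emph{tiles}. A dummy hub needs no spine and serves as the port of all its cells.

The start of each wall has moved by $O(\rho_s)$. Every other corner $x$ on it is within $O(d(x))$ of two distinct hubs, so $d(x)=\Omega(M\rho_s)$. This is therefore a move of the permitted kind.

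Let $\mu(x)$ be the distance from $x$ to the nearest port. Outside the zones, $\mu=\Theta(d)$. For a point $x$ of a cell with port $y$,
\begin{equation}\label{eq:port}
|xy|=O(\mu(x)).
\end{equation}
Outside the zone this is Lemma~\ref{lem:roof}(a). Inside it, an upper or lower cell is seen from $y$ at angle at least $\sigma/3$ from the axis, while the ports are seen within angle $\sigma^2$. An end cell lies beyond all the ports.

\section{Degree-Three Construction}\label{sec:graph}

We are ready to define the spanner $H$. For now, its vertices include the dummy hubs.

\subsection{The algorithm}

A point $p$ that is not a port is \emph{clear} of a wall if its distance from the wall is at least $\zeta\mu(p)$. Given $O(1)$ points, each at distance $\Omega(\mu)$ from one end of a wall, we can make them all clear by tilting the wall about that end through an angle at most $1/M$. This is because each point forbids only a range of $O(\zeta)$ angles. Lemma~\ref{lem:sparse} and \eqref{eq:port} supply the bound of $O(1)$ for a zone, for the neighborhood of a corner or a middle cut, and for the part of a wall at distances between $l$ and $O(l)$ from its hub.

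Let $c_1=c_0\delta/10$. Tilting the spine walls and roofs first, and the other walls afterward in order of creation, we obtain the following properties.
\begin{enumerate}
\item[(G1)] Only ports lie on walls. The other points of a zone are clear of all walls.
\item[(G2)] Every point $p$ other than a port is clear of all middle cuts and is at distance at least $\zeta\mu(p)$ from all corners.
\item[(G3)] Points at distance at least $c_1|e|/2$ from both ends of $e$ are clear of its roofs.
\end{enumerate}
The spines and darts are now fixed. We will impose one further condition on the tilts of the other walls in Lemma~\ref{lem:clear}.

\paragraph{Paths in the tiles.}
In each spine, connect the points from left to right. Each edge lies in one slab, and the path is tame by the choice of the vertical.

In each cell we will apply Lemma~\ref{lem:path}, with $y$ its port and $h$ the coordinate along the bisector of its angle at $y$. This angle is less than $3\pi/4$ except in an end cell, where we use the choice of the vertical instead. In both cases $h(p)=\Omega(|py|)$. The counting hypothesis follows from \eqref{eq:port} and Lemma~\ref{lem:sparse}. For a dart, let $g$ be the signed distance to the line of its middle cut, and construct its path now. We construct the paths of the other cells later.

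\paragraph{Strings.}
Draw a skeleton edge $e=ab$, of length $L$, with $a$ on the left and its front up. Let $m$ be the peak of its inner roof, and let $x,x'$ be the last vertices of the paths in its left and right darts.

If $m$ is on or below the segment $xx'$, this segment lies in the darts, and it is the \emph{string} of $e$. Otherwise the string is the upper convex hull of the vertices in the triangle $xmx'$, and its slopes have absolute value at most $2\beta$. All points of $P$ on the string count as its vertices.

At $m$ and $x'$, the functions of the left dart satisfy $h=\Omega(L)$ and $g\le0$, whereas $g(x)=\Omega(\zeta L)$ by (G2). So the line through $x$ in Lemma~\ref{lem:path}(b) separates the path of the left dart from the triangle $xmx'$. The same holds at $x'$.

\begin{lemma}\label{lem:where}
The string of $e$ meets no zone other than those of $a$ and $b$. It lies in the union of the darts of $e$, the family of $e$, and, at an end where $e$ is axial, the slab between the dart's port and the end port.
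\end{lemma}
\begin{proof}
Below the point $\lambda a+(1-\lambda)b$, the string has depth $O(\lambda\rho_a+(1-\lambda)\rho_b)$. By Lemma~\ref{lem:room}(d), it avoids the other zones. Outside the zones of $a$ and $b$, each of its points $z$ is within $O(M^{-1/3})d(z)$ of $T_e$ or of a dart. Lemmas~\ref{lem:family} and~\ref{lem:roof}(b) place this part in the darts and the family.

If the string leaves the dart within the zone of $a$, its direction there differs from that of the inner roof by at most $2\beta$. If $e$ is not axial, this direction points away from both spine walls of the dart. So the string crosses the inner roof and stays in the adjacent cell, by Lemma~\ref{lem:roof}(c). If $e$ is axial, it may instead enter the last slab. The opposite wall of that slab diverges from the axis at angle at least $\alpha/7\gg\beta$, so the string continues into the end cell.
\end{proof}

\begin{lemma}\label{lem:clear}
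The remaining walls can be tilted so that, in addition to (G1)--(G3), the following hold.
\begin{enumerate}
\item[(G4)] A point $p$ in the family of $e$ that is within $\zeta\mu(p)$ of the string of $e$ is clear of all walls other than the roofs of $e$.
\item[(G5)] For every point $p$ other than a port, the disk $B(p,c\zeta\mu(p))$ meets at most one wall.
\end{enumerate}
\end{lemma}
\begin{proof}
For (G4), bent chords and other roofs are excluded by Lemma~\ref{lem:roof}(b). An arm, spoke, or ray of the family makes an angle at least $\xi/2$ with $e$. Outside the darts, the string has slopes at most $2\beta\ll\xi$, and so does the inner roof. Hence such a wall comes relatively close to either of them only at distances from its hub that are within a constant factor of each other. This involves $O(1)$ points, which we include when tilting the wall.

For (G5), we may assume that $p$ is outside the zones. If two walls meet the disk, then two sides of one cell do. By (G2) they have no corner nearby, so for small $c$ they are nearly parallel. This contradicts fatness unless the cell was truncated and one of the sides is on an inner roof. In that case the other side cannot be an arm, spoke, or ray, because of its angle with $e$. The remaining possibilities are excluded by (G2) and Lemma~\ref{lem:roof}(b).
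\end{proof}

\paragraph{Selecting string edges.}
Let $x=p_0,p_1,\dots,p_n=x'$ be the vertices of the string. Call a vertex \emph{initial} if the hub of its tile is within $\delta L$ of $a$, and \emph{final} if that hub is within $\delta L$ of $b$. By Lemma~\ref{lem:cover}, a vertex that is not initial is at distance at least $c_1L$ from $a$, and symmetrically for $b$. Let $p_j$ be the first final vertex, and let $p_i$ be the last initial vertex before it. The vertices strictly between them lie in cells of the family, and they are clear of all walls by (G3) and (G4).

Add the edge $p_ip_{i+1}$ to $H$. Whenever an added edge arrives at $p_l$ with $l<j$, let $p_{l'}$ be the last vertex before $p_j$ in the same cell, and add $p_{l'}p_{l'+1}$. We call these the \emph{selected} edges. If $l=l'$, then $p_l$ has two selected edges, and we call it a \emph{double} vertex. A cell containing a double vertex contains no other end of a selected edge.

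The vertex $p_i$ may be very near the inner roof. If $i>0$, $p_i$ is not a port, and it is within $\omega\mu(p_i)$ of that roof, we \emph{transfer} $p_1,\dots,p_i$: we remove them from their cells and append them to the path of the dart. Each of them lies between the dart and the segment $xp_i$. It is therefore within $O(\omega)\mu$ of the dart, and so outside the zones by (G1). We do the same at $p_j$.

The next lemma allows us to lower the degree of a double vertex.

\begin{lemma}\label{lem:rise}
Let $p$ be a string vertex that is neither initial nor final, and let $s$ be the hub of its cell. Then $p$ is higher than $s$ by at least $3\gamma|ps|$.
\end{lemma}
\begin{proof}
Suppose not. Put $l=|ps|$, so that $l=O(L/c_0)$. By Lemma~\ref{lem:room}(d), $p$ is at most $\gamma l$ below the line of $e$. Hence the whole segment $sp$ is at most $4\gamma l$ below this line.

We first claim that no hub on or below $e$ lies directly above a point $y\in sp$ with $|ys|\ge\sqrt\gamma\,l$. Take such a hub with $y$ nearest to $p$. If a skeleton edge separated it from $y$, we could follow that edge toward $p$. It crosses neither $sp$ nor $e$, and by Lemma~\ref{lem:room}(c,d) it does not pass between $p$ and $e$. So it would end at another such hub, nearer to $p$. The hub is therefore visible from $y$, and $D(y)\le4\gamma l$. This contradicts Lemma~\ref{lem:cover}.

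Since $s$ is at distance more than $\delta L$ from both ends of $e$, the claim shows that $sp$ passes under neither end. It cannot leave the tall triangle through its upper sides, so $s$ lies directly below $e$, at depth at most $4\gamma l$. If $e$ is stout, this contradicts its empty rhombus.

So $e$ is a piece, and its floor passes on or above $s$. At horizontal distance $z$ from $s$, the floor has depth at most $4\gamma l+4\theta z$. Suppose it has a vertex at distance $z\in[\sqrt\gamma\,l,\,l/2]$ in the direction of $p$. By the claim, this vertex is below the corresponding point $y\in sp$, and hence visible from it. Then $D(y)\le8\gamma l+4\theta z$, again contradicting Lemma~\ref{lem:cover}, since $\theta\ll c_0$.

Thus a single floor edge spans this range. At $z=\sqrt\gamma\,l$ its depth is at most $\sqrt\gamma\,l$, but Lemma~\ref{lem:room}(b) makes the depth $\Omega(\eta)l$. This is impossible because $\gamma\ll\eta$.
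\end{proof}

\paragraph{The remaining paths.}
In a cell other than a dart that has no double vertex, apply Lemma~\ref{lem:path} to the remaining points, with $g$ constant.

Suppose a cell with port $y$ has a double vertex $p$. Let $g$ be the signed distance below a supporting line of the string at $p$, and let $R$ be the diameter of the cell's point set. All these points have $g\ge0$. Otherwise the segment from $p$ to such a point would enter the empty region between the string and $xmx'$, which it could leave only through a dart. The cell has angle about $\gamma$ or less, so by Lemma~\ref{lem:rise} all its directions from the hub rise at angle at least $\gamma\gg\beta$. It follows that $g(y)=\Theta(R)$, and by \eqref{eq:port} that $\mu(p)=\Theta(R)$. Apply Lemma~\ref{lem:path} with this $g$.

If $p$ is last on the path, do nothing more. Otherwise let $u$ and $z$ be its predecessor and successor. Replace $upz$ by the edge $uz$, and attach $p$ by one \emph{pendant} edge. This edge is $pu$ if $|pu|\le\min(|pz|,\omega\mu(p))$, and it is $pz$ otherwise.

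\begin{lemma}\label{lem:pendant}
The pendant edge at $p$ is at distance $\Omega(\zeta)\mu(p)$ from all walls. Its length is $O(|pq|)$ for every other vertex $q$ of the cell's path.
\end{lemma}
\begin{proof}
The first claim is immediate for $pu$. For $pz$, Lemma~\ref{lem:path}(b) gives $g(z)=O(\omega)R$, so $\mu(z)=\Theta(R)$. Outside the horizontal range of the string, the inner roof lies between the cell and the supporting line. As the hub is far from $a$ and $b$, (G3) prevents $z$ from lying there. Hence $z$ is within $O(\omega)R$ of the string, and it is clear of all walls by (G3) and (G4). The first claim now follows from convexity of the cell.

Since $|pz|=O(\mu(p))$, the pendant edge has length $O(\min(|pu|,|pz|))$. This is $O(|pq|)$ because the original path is tame.
\end{proof}

\paragraph{Links.}
We call the paths in the tiles \emph{curves}. The curve of a left dart includes its transferred vertices. If it ends at $p_i$, we extend it by the selected edge $p_ip_{i+1}$, and symmetrically on the right. These extended curves are tame by Lemma~\ref{lem:path}(b).

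Call a pair $p,q$ \emph{tight} if $|pq|\le\tau\mu(p)$, neither point is a double vertex, and no curve contains both.

\begin{lemma}\label{lem:two}
For a tight pair $p,q$, the disk $B=B(p,\sqrt\tau\,\mu(p))$ contains no port and meets exactly two curves, which are disjoint in $B$. It meets no other edge constructed so far.
\end{lemma}
\begin{proof}
Either the points are in different tiles or one of them was transferred. So $p$ is within $O(\omega)\mu(p)$ of a wall, and it is outside the zones. By (G5), only the two cells along this wall are nearby. Transferred parts of a curve stay within $O(\omega)\mu$ of their dart, and pendant edges avoid $B$ by Lemma~\ref{lem:pendant}.

Suppose a selected edge of $e$ meets $B$. By (G4), the wall is a roof of $e$. By (G3), $p$ is within $c_1L/2$ of an end of $e$, say $a$, and so the edge is $p_ip_{i+1}$. If this edge is not part of the dart's curve, then nothing was transferred at this end, and one of $p,q$ is on the dart's path. The line of Lemma~\ref{lem:path}(b) at $x$ separates that point from the string. The distance bound in that lemma then puts $x$, and hence $p_i$, within $O(\sqrt\tau)\mu(p)$ of $p$. But then $p_i$ would have been transferred.

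Finally, the curves lie in different cells, apart from extensions along a string. We show in Lemma~\ref{lem:plane}, without using links, that these cross nothing.
\end{proof}

Let $C$ be the tameness constant of the curves, which does not depend on $\tau$. Process the tight pairs by increasing distance. If an earlier link meets the disk $B(p,(2C+2)|pq|)$, do nothing. Otherwise add a \emph{link} as follows.

The segment $pq$ contains a subsegment that runs from the curve of $p$ to the curve of $q$ and meets neither in between. Follow the first curve from $p$ to this subsegment, on the side from which it leaves, cross along it, and follow the second curve to $q$. This route has length at most $(2C+1)|pq|$. Pull it taut without crossing either curve. It stays in $B$ and bends only at vertices, so two consecutive vertices on it lie on different curves. The link is the segment between them.

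\subsection{The analysis}

We verify planarity, the degree bound, and the stretch factor in turn.

\begin{lemma}\label{lem:plane}
The graph $H$ is plane.
\end{lemma}
\begin{proof}
The paths in the tiles are simple and lie in the interiors of their tiles, except at ports. A pendant edge at $p$ belonged to the original simple path and shares an end with the new edge $uz$. It could overlap $uz$ only if $p$ lay on $uz$. Then $uz$ would run along the string, and the next string vertex would be in the same cell as $p$, which is impossible for a double vertex.

A string contained in the darts meets their paths only at $x$ and $x'$, by the separating lines. For any other string, the region between it and $xmx'$ contains no point of $P$. An edge in a tile that crossed the string would enter this region. It cannot leave across the string again, by convexity. It cannot leave across $xm$ or $mx'$ either, because these segments lie in the darts, whose paths are behind the separating lines. An edge that runs along the string joins two string vertices in one convex cell or slab. It therefore overlaps no selected edge, since those join different tiles, and no transferred part, whose vertices were removed from their cells. Different strings use different cells and slabs, by Lemma~\ref{lem:where}.

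A link crosses neither of its two curves, and by Lemma~\ref{lem:two} it meets no other edge constructed before the links. It is disjoint from the earlier links by the rule for adding it.
\end{proof}

\begin{lemma}\label{lem:degree}
Every point of $P$ has degree at most three in $H$.
\end{lemma}
\begin{proof}
A port has at most two spine edges and one edge of its cell's curve. By Lemma~\ref{lem:where}, it can receive a further selected edge only if it is an end port. It then receives only one, and an end port has only one spine edge.

A double vertex has two selected edges and one other edge. Every remaining vertex has at most two edges on its own curve. It may also have a selected edge, a pendant edge, or a link, but at most one of each. The first two do not occur together, because a cell with a double vertex contains no other end of a selected edge. A link does not occur with either of them, by Lemma~\ref{lem:two}.
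\end{proof}

\begin{lemma}\label{lem:stretch}
The graph $H$ has constant stretch factor.
\end{lemma}
\begin{proof}
By tameness, \eqref{eq:port}, and Lemma~\ref{lem:pendant}, each vertex $p$ has a path of length $O(\mu(p))$ to a port on its curve, or on the curve to which it is attached. The ports of a hub $s$ are joined by paths of length $O(\rho_s)$. Represent each hub by one of its ports.

Consider a skeleton edge $ab$ of length $L$. Its selected edges, together with the tame paths between consecutive ones, join $p_i$ to $p_j$ in length $O(L)$. So $H$ has a path of length $O(L)$ from a hub within $\delta L$ of $a$ to a hub within $\delta L$ of $b$.

Substitute these paths into Lemma~\ref{lem:route}. Any two hubs $s,s'$ are then joined by paths of $H$ of total length at most $C'|ss'|$, for a constant $C'$, and jumps of total length at most $7\delta|ss'|<|ss'|/2$. Each jump is shorter than $|ss'|$. Induction on distance gives
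\[\dist_H(s,s')\le C'|ss'|+2C'\cdot\tfrac12|ss'|=2C'|ss'|.\]
With \eqref{eq:sep} and tameness of the spines, this bounds the stretch between any two ports.

Now let $p,q$ be arbitrary. If $|pq|>\tau\mu(p)$, both points have paths of length $O(|pq|)$ to ports, and we are done. Suppose $|pq|\le\tau\mu(p)$. If they lie on one curve, use tameness. If one is a double vertex, the other is on the path of the same cell, and we use Lemma~\ref{lem:pendant}. Otherwise the pair is tight. There is then a link of length $O(|pq|)$ within distance $O(|pq|)$ of $p$. By Lemma~\ref{lem:two} it joins the curves of $p$ and $q$, and tameness completes the proof.
\end{proof}

Combining these lemmas gives our main result.

\begin{theorem}[Degree-Three Plane Spanner]\label{thm:main}
\thmMain
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:plane}, \ref{lem:degree}, and~\ref{lem:stretch}, $H$ is a plane $t$-spanner in which every point of $P$ has degree at most three. The constant $t$ does not depend on how far away the dummy hubs are. Place them at distance greater than $t\cdot\operatorname{diam}P$ from $P$. No shortest path between points of $P$ then visits them, so we may delete them.
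\end{proof}

\section{Lightweight Spanners and Unit Disk Graphs}

Removing edges preserves both planarity and the degree bound, so we can prune the spanner afterward.

\begin{theorem}[Lightweight Spanner]\label{thm:light}
\thmLight
\end{theorem}
\begin{proof}
Apply the theorem of Alth\"ofer et al.~\cite{addjs} to the graph $H$ of Theorem~\ref{thm:main}. The resulting subgraph has stretch $(2r+1)t$ and at most $(1+1/r)n$ edges. Its weight is at most twice that of a minimum spanning tree of $H$. Replacing each edge of the Euclidean minimum spanning tree by a shortest path in $H$ shows that the lightness is at most $2t$.
\end{proof}

A \emph{unit disk graph} joins two points whenever their distance is at most one. The star with five leaves is such a graph, so a connected topology of degree three must sometimes use longer edges. A constant factor in length is enough.

\begin{theorem}[Unit Disk Topology]\label{thm:udg}
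\thmUDG
\end{theorem}
\begin{proof}
Take the spanner of Theorem~\ref{thm:light} with $r=1$, let $t'=3t$, and delete its edges longer than $t'$. The ends of an edge $pq$ of $G$ were joined by a path of length at most $t'|pq|\le t'$, and this path survives. Concatenating these paths along a shortest path of $G$ proves the bound.
\end{proof}

\section{Conclusions}

We have shown that three is the smallest maximum degree for which every finite planar point set has a plane spanner of constant stretch, and that such a spanner can also be light and nearly as sparse as a tree.

Our proof gives a very large stretch factor, both because of its hierarchy of constants and because it uses Ramsey's theorem. Finding a moderate constant is the most natural next problem. We have also not analyzed the running time of the construction. In particular, it remains open whether the topology of Theorem~\ref{thm:udg} can be built in as few distributed rounds as those of \cite{kpx,ek}.

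\end{document}
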